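\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathsf{E}}
\def\P{\mathsf{P}}
\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\FI{\mathbb{F}^{I}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\title[The Innovations Problem with State-Dependent Sensors]{When Do the Innovations Generate the Observations?\\ A Sharp Criterion and Two-Regime Counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A decision maker observes $dY_t=h(t,Y_t,Z)\,dt+dW_t$, where $h$ is bounded and the hidden signal $Z$ is independent of the noise. The innovations problem of Frost and Kailath asks whether the forecast errors of the optimal filter carry the same information as $Y$. This is known to be so when $h$ does not depend on $Y$, and for smooth Markovian models. We determine exactly how much continuity in $Y$ is needed. The answer is positive for all signals and all $h$ with modulus of continuity $\omega$ if and only if $\int_0^1(r\,\omega(r)^2)^{-1/3}dr=\infty$. Thus it is positive for the modulus $r\log^{3/2}(1/r)$, and negative for any higher power of the logarithm and in every H\"older class. The counterexamples are scalar, time-homogeneous and Markovian, with two hidden regimes. We also prove that the answer is negative for $dY_t=Z\sgn(Y_t)\,dt+dW_t$, where $Z$ is a fair coin. In these models the state equation is strongly solvable, but the filter is not a function of the Brownian motion that drives it. We apply the results to the separated problem of a model of public debt with unobserved growth.
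\end{abstract}

\maketitle

{\textbf{MSC2020 subject classification}}: 60G35, 93E11, 60H10, 93E20, 60J55.

\section{Introduction}

A government that manages its debt cannot see which phase of the business cycle the economy is in, and has to infer it from data. The usual way to solve a control problem of this kind is to replace the hidden regime by its conditional law, and to rewrite the dynamics in terms of the cumulated forecast errors, or \emph{innovations}. These form a Brownian motion, so that one arrives at a fully observed \emph{separated problem}. Callegaro, Ceci and Ferrari \cite{CCF} follow this route for the optimal reduction of public debt. They meet the same difficulty at two points. They note that the innovations might generate a smaller filtration than the observations. They also base the equivalence of the two control problems on strong uniqueness for the filtering system, which they obtain when the drift of the observed indicator is locally Lipschitz in its current value.

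Both points are instances of the \emph{innovations problem}, raised by Frost and Kailath \cite{FK}: can the observations be recovered causally from the innovations? We study it for the model
\[
dY_t=h(t,Y_t,Z)\,dt+dW_t,
\]
in which a bounded \emph{sensor} $h$ depends on a hidden signal and on the current observation. The classical positive results exclude the dependence on $Y$ or require it to be smooth. The classical counterexample, built on Tsirelson's equation, uses a drift that depends on the whole past of $Y$. In between lie the Markovian models with nonsmooth coefficients. Here one might expect a positive answer with no regularity at all, since the equation for $Y$ has a unique strong solution for every bounded measurable $h$. We show that this is false, and we find the exact threshold.
\vspace{0.15cm}

\textbf{Our Contributions.} Firstly, we prove that the innovations generate the observations, in any dimension and for any signal, if $h$ has a modulus of continuity $\omega$ in the observed variable with
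\begin{equation}\label{crit}
\int_0^1\frac{dr}{\big(r\,\omega(r)^2\big)^{1/3}}=\infty .
\end{equation}

Secondly, for \emph{every} modulus that violates \eqref{crit} we construct a scalar time-homogeneous model, with a two-state Markov chain as its signal, in which they do not. For $\omega(r)=r\log^\beta(1/r)$ near zero, the answer is therefore positive exactly when $\beta\le 3/2$. For comparison, Osgood's condition for ordinary differential equations reads $\beta\le1$.

Thirdly, we show that the failure is not confined to purpose-built coefficients. It occurs for
\begin{equation}\label{bang}
dY_t=Z\sgn(Y_t)\,dt+dW_t,\qquad Y_0=0,\qquad \P(Z=1)=\P(Z=-1)=\tfrac12,
\end{equation}
that is, when one tests whether a Brownian motion is pushed towards the origin or away from it. In both examples a controller who uses only the innovations can be strictly worse off than one who uses the observations. In the model of \cite{CCF}, it follows that the Lipschitz hypothesis behind strong uniqueness cannot be replaced by H\"older continuity of any order.

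The mechanism is as follows. Take two versions of the system with the same innovations. Let $\delta$ be the difference of the observations and $v$ that of the filters. The noise averages out the direct effect of $\delta$ on the drift of $Y$. But $h(t,Y_t,\cdot)$ is also the \emph{diffusion} coefficient of the filter, and there no cancellation takes place. Roughly,
\[
d\delta=v\,dt,\qquad dv=\omega(|\delta|)\,dB .
\]
This system doubles a discrepancy of size $r$ in a time of order $(r/\omega(r))^{2/3}$. Condition \eqref{crit} says that these times, taken over the dyadic scales, have an infinite sum. When the sum is finite, an infinitesimal discrepancy becomes visible in finite time.
\vspace{0.15cm}

\textbf{Related Literature.} For sensors that do not depend on $Y$, the innovations problem was solved by Clark \cite{Clark} in the bounded case and by Allinger and Mitter \cite{AM} under square integrability. Krylov \cite{Krylov} treated partially observed diffusions with smooth coefficients. Bene\v{s} \cite{Benes} deduced from Tsirelson's example \cite{Ts} that the answer is negative under general feedback, and \"Ust\"unel \cite{Us} characterized the positive cases by an entropy identity. We refer to \cite{Heunis} for a survey. The filtering equations can be derived without settling the question \cite{FKK}, and separated problems can be driven by $Y$ itself under a reference measure, as in \cite{FP} and the recent \cite{CF}. We know of no published result that locates the regularity threshold or that decides the case \eqref{bang}.

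Our proofs use several earlier ideas. Barlow \cite{Barlow} showed that a rough diffusion coefficient can rule out strong solutions by separating nearby paths. Gomez, Lee, Mueller, Neuman and Salins \cite{GLMNS} studied the system $d\delta=v\,dt$, $dv=|\delta|^\alpha dB$, and we borrow their time change to integrated Brownian motion. The exponent $2/3$ is familiar from the Lyapunov exponents of nilpotent linear systems \cite{PW}. To average the drift we use the transformation of Zvonkin \cite{Zv} and an estimate of Davie \cite{Davie}.
\vspace{0.15cm}

\textbf{Outline of the Paper.} Section \ref{sec:setting} describes the model and states the two theorems. Section \ref{sec:positive} proves that \eqref{crit} is sufficient. Section \ref{sec:negative} contains the counterexamples, and Section \ref{sec:control} returns to the separated problem. Appendix \ref{app} deals with two limiting systems.

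\section{Setting and Problem Formulation}\label{sec:setting}

\subsection{The Setting}

On a complete probability space $(\Omega,\mathcal F,\P)$, let $W$ be a $d$-dimensional Brownian motion. Let $Z$ be an independent random variable with law $\mu$ on a standard Borel space $E$. In applications $Z$ is the whole path of a hidden process. A \emph{sensor} is a bounded Borel function $h:[0,\infty)\times\R^d\times E\to\R^d$. The observation solves
\begin{equation}\label{obs}
dY_t=h(t,Y_t,Z)\,dt+dW_t,\qquad Y_0=0 .
\end{equation}
This equation has a pathwise unique strong solution \cite{Zv,Ve}. We write $\HH=(\mathcal H_t)_{t\ge0}$ for the filtration of $Y$. All filtrations are augmented in the usual way.

By Bayes' formula, the conditional law of $Z$ given $\mathcal H_t$ has a density $\rho_t$ with respect to $\mu$, proportional to
\[
\exp\Big(\int_0^th(s,Y_s,z)\cdot dY_s-\frac12\int_0^t|h(s,Y_s,z)|^2ds\Big).
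\]
The \emph{innovation process} is
\[
I_t:=Y_t-\int_0^t\widehat h_s\,ds,\qquad\text{where}\quad \widehat h_t:=\int_E h(t,Y_t,z)\rho_t(z)\,\mu(dz).
\]
It is an $\HH$-Brownian motion \cite{FKK,LS}, and It\^o's formula gives
\begin{equation}\label{KS}
d\rho_t(z)=\rho_t(z)\,e_t(z)\cdot dI_t,\qquad \rho_0=1,\qquad e_t(z):=h(t,Y_t,z)-\widehat h_t .
\end{equation}
The filtration $\FI=(\mathcal F^I_t)_{t\ge0}$ of $I$ is contained in $\HH$.

\subsection{The Innovations Problem}

The question is whether $\FI=\HH$.

\begin{definition}
A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. A sensor is \emph{$\omega$-continuous} if, for some constant $C$,
\[
|h(t,y,z)-h(t,y',z)|\le C\omega(|y-y'|)\qquad\text{for all }t,y,y',z .
\]
\end{definition}

\begin{theorem}\label{thm:main}
For a modulus $\omega$, the following are equivalent.
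\begin{enumerate}[(i)]
\item Condition \eqref{crit} holds.
\item $\FI=\HH$ for every dimension $d$, every signal and every $\omega$-continuous sensor.
\item $\FI=\HH$ for every scalar model $dY_t=Z_t\,h(Y_t)\,dt+dW_t$ in which $(Z_t)$ is a Markov chain on $\{-1,1\}$ and $h$ is bounded and $\omega$-continuous.
\end{enumerate}
If \eqref{crit} fails, there is a model as in (iii) with $\mathcal F_T^I\neq\mathcal H_T$ for every $T>0$.
\end{theorem}

\begin{theorem}\label{thm:sign}
In the model \eqref{bang} one has $\mathcal F_T^I\ne\mathcal H_T$ for every $T>0$.
\end{theorem}

Clearly (ii) implies (iii). We prove that (i) implies (ii) in the next section. The last assertion of Theorem \ref{thm:main}, and with it the remaining implication, is contained in Proposition \ref{prop:cont}.

\section{Recovering the Observations from the Innovations}\label{sec:positive}

We start with the averaging effect of the noise.

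\begin{lemma}\label{lem:davie}
Let $F:[0,1]\times\R^d\to\R$ be bounded and Borel, and continuously differentiable in space with bounded gradient. Let $\xi$ be the sum of a Brownian motion and the time integral of a progressive process bounded by $C_0$. Then
\[
\E\sup_{t\le s}\Big|\int_0^t\nabla F(u,\xi_u)\,du\Big|\le C\|F\|_\infty\sqrt s,\qquad s\le1,
\]
where $C$ depends only on $d$ and $C_0$.
\end{lemma}

\begin{proof}
Let $\|F\|_\infty\le 1$ and let $B$ be a Brownian motion. By \cite[Proposition 2.1]{Davie},
\[
\E\Big|\int_0^1\big(F(u,B_u+x)-F(u,B_u)\big)du\Big|^4\le C|x|^4 .
\]
Divide by $|x|^4$ and let $x\to0$. Scaling and the Markov property then yield
$\E|\int_t^{t'}\nabla F(u,B_u)du|^4\le C|t'-t|^2$.
By Kolmogorov's chaining argument, the supremum in the statement has $L^4$-norm at most $C\sqrt s$ when $\xi=B$. Girsanov's theorem and H\"older's inequality give the general case.
\end{proof}

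\begin{proof}[Proof of Theorem \ref{thm:main}, (i) $\Rightarrow$ (ii)]
For $0<r\le1$ set
\[
\vartheta(r):=\big(r/\omega(r)\big)^{2/3},\qquad w(r):=r^{1/3}\omega(r)^{2/3}.
\]
By concavity, $\vartheta$ is nondecreasing and at most $1$. Hence \eqref{crit} is equivalent to $\sum_j\vartheta(2^{-j})=\infty$. Moreover,
\begin{equation}\label{scales}
w\vartheta=\omega\vartheta^{3/2}=r,\qquad w=\omega\sqrt\vartheta\le\omega,\qquad w(r/2)\le2^{-1/3}w(r).
\end{equation}
Below, $C$ depends only on $d$, on $\|h\|_\infty$, and on the constant of $\omega$-continuity.
\vspace{0.1cm}

\emph{Step 1.} As in \cite{YW}, let $(Y,I)$ and $(Y',I)$ be copies of the original pair that are conditionally independent given $I$. Since $I$ is an $\HH$-Brownian motion, the conditional law of $(Y_s)_{s\le t}$ given $I$ depends only on $(I_s)_{s\le t}$. The same is then true of $(Y_s,Y'_s)_{s\le t}$, so $I$ is a Brownian motion in the filtration $(\mathcal G_t)$ of $(Y,Y')$. If $Y=Y'$, the conditional law is a point mass, and $Y$ is $\FI$-adapted. It is thus enough to prove that $\delta:=Y'-Y$ vanishes.

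Primes will denote quantities attached to $Y'$. Let $\psi_t:=\sqrt{\rho_t}$, a unit vector of $L^2(\mu)$, and $v_t:=\|\psi'_t-\psi_t\|$, where the norm is that of $L^2(\mu)$. By \eqref{KS},
\begin{equation}\label{sqrt}
d\psi_t=\tfrac12\psi_t\,e_t\cdot dI_t-\tfrac18\psi_t|e_t|^2dt .
\end{equation}
Since $\|\rho'_t-\rho_t\|_{L^1(\mu)}\le2v_t$ and $\dot\delta_t=\widehat h'_t-\widehat h_t$, we have
\begin{equation}\label{coef}
|\dot\delta_t|+\sup_z|e'_t(z)-e_t(z)|\le C\big(\omega(|\delta_t|)+v_t\big).
\end{equation}
The drift and diffusion coefficients of $\psi'-\psi$ therefore obey the same bound in $L^2(\mu)$.
\vspace{0.1cm}

\emph{Step 2.} Define
\[
\sigma_j:=\inf\{t\ge0:\ |\delta_t|\ge2^{-j}\ \text{or}\ v_t\ge w(2^{-j})\},\qquad j\ge0 .
\]
We claim that there is $\kappa\in(0,1)$, independent of $j$, such that
\begin{equation}\label{cross}
\P\big(\sigma_j-\sigma_{j+1}\le\kappa\vartheta(2^{-j})\,\big|\,\mathcal G_{\sigma_{j+1}}\big)\le\tfrac12\qquad\text{on }\{\sigma_{j+1}<\infty\}.
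\end{equation}
Write $r=2^{-j}$, $\tau=\sigma_{j+1}$, $s=\kappa\vartheta(r)$ and $\sigma=\sigma_j\wedge(\tau+s)$, and let $\E_\tau$ be the expectation given $\mathcal G_\tau$. On $[\tau,\sigma]$ the right-hand side of \eqref{coef} is at most $C\omega(r)$. Applying Doob's inequality for each $z$ and integrating against $\mu$, we obtain
\begin{equation}\label{vest}
\E_\tau|v_\sigma-v_\tau|\le C\omega(r)\sqrt s=C\sqrt\kappa\,w(r),
\qquad
\E_\tau\sup_{\tau\le t\le\tau+s}\|\psi_t-\psi_\tau\|\le C\sqrt s .
\end{equation}

To estimate $\delta$, put $F(t,y):=\int h(t,y,z)\rho_\tau(z)\mu(dz)$ and write
\begin{align*}
\dot\delta_t={}&\int h(t,Y'_t,\cdot)(\rho'_t-\rho_t)\,d\mu+\int\big(h(t,Y'_t,\cdot)-h(t,Y_t,\cdot)\big)(\rho_t-\rho_\tau)\,d\mu\\
&+\big(F(t,Y'_t)-F(t,Y_t)\big).
\end{align*}
Integrate over $[\tau,\sigma]$. The first term contributes at most $Cw(r)s=C\kappa r$. By \eqref{vest}, the second contributes at most $C\omega(r)s^{3/2}=C\kappa^{3/2}r$ in conditional mean.

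For the third term, let $F^\eps$ be a spatial mollification of $F$, so that $F^\eps\to F$ uniformly, and define the matrix
\[
A_t:=\int_0^1\!\!\int_\tau^t\nabla F^\eps(u,Y_u+\lambda\delta_u)\,du\,d\lambda .
\]
The field $F$ is $\mathcal G_\tau$-measurable, and each $Y+\lambda\delta$ is a Brownian motion with bounded drift. Lemma \ref{lem:davie} thus gives $\E_\tau\sup_{[\tau,\tau+s]}|A|\le C\sqrt s$, uniformly in $\eps$. An integration by parts shows that
\[
\int_\tau^\sigma\big(F^\eps(t,Y'_t)-F^\eps(t,Y_t)\big)dt=\int_\tau^\sigma\dot A_t\delta_t\,dt=A_\sigma\delta_\sigma-\int_\tau^\sigma A_t\dot\delta_t\,dt .
\]
The norm of the right-hand side has conditional mean at most $C\sqrt s\,(r+s\omega(r))\le C\sqrt\kappa\,r$. Letting $\eps\downarrow0$ and adding the three contributions, we find
\begin{equation}\label{dest}
\E_\tau|\delta_\sigma-\delta_\tau|\le C\sqrt\kappa\,r .
\end{equation}

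If $\sigma_j\le\tau+s$, then by \eqref{scales} either $|\delta_\sigma-\delta_\tau|\ge r/2$ or $v_\sigma-v_\tau\ge(1-2^{-1/3})w(r)$. For small $\kappa$, the claim now follows from \eqref{vest}, \eqref{dest} and Markov's inequality.
\vspace{0.1cm}

\emph{Step 3.} By \eqref{cross} there is $c>0$ with $\E e^{-\sigma_j}\le(1-c\vartheta(2^{-j}))\,\E e^{-\sigma_{j+1}}$ for all $j$. Hence
\[
\E e^{-\sigma_J}\le\prod_{j\ge J}\big(1-c\vartheta(2^{-j})\big)=0 .
\]
So $\sigma_J=\infty$ a.s.\ for every $J$, and $\delta\equiv0$.
\end{proof}

\section{Counterexamples with Two Hidden Regimes}\label{sec:negative}

In this section $(Z_t)$ is a Markov chain on $\{-1,1\}$ with uniform initial law and arbitrary jump rates, possibly zero. With a view to the debt model, we allow additional observed coordinates. Fix $\mathbf a,\mathbf b\in\R^d$ with first components $1$ and $0$, respectively. For a bounded Borel function $h:\R\to\R$, consider
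\begin{equation}\label{two}
dY_t=Z_tH(Y_t^1)\,dt+dW_t,\qquad H(y):=h(y)\mathbf a+\mathbf b .
\end{equation}
For $d=1$ this is the model of Theorem \ref{thm:main}(iii). The processes $\eta:=Y^1$ and $m_t:=\E[Z_t|\mathcal H_t]\in(-1,1)$ start from zero and solve the filtering system (see \cite[Chapters 8 and 9]{LS})
\begin{equation}\label{sys}
d\eta_t=m_th(\eta_t)\,dt+dI^1_t,\qquad dm_t=\Lambda(m_t)\,dt+(1-m_t^2)H(\eta_t)\cdot dI_t .
\end{equation}
Here $\Lambda$ is an affine function determined by the jump rates.

\subsection{Two Solutions Driven by the Same Innovations}

A \emph{pair} consists of two solutions $(\eta,m)$, $(\eta',m')$ of \eqref{sys} with values in $\R\times(-1,1)$, adapted to one filtration and driven by the same Brownian motion of that filtration. Their initial values are arbitrary. A pair restarted at a stopping time is again a pair under the conditional law.

We shall argue by contradiction. The first lemma provides pairs that are distinct but arbitrarily close.

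\begin{lemma}\label{lem:close}
Suppose that $\mathcal F^I_T=\mathcal H_T$ for some $T>0$. Then, for $n>1/T$, there are continuous adapted processes $(\eta^n,m^n)$ such that
\begin{enumerate}[(i)]
\item $(\eta,m)$ and $(\eta^n,m^n)$ form a pair on $[1/n,T]$, and $\eta^n_{1/n}\ne\eta_{1/n}$ a.s.;
\item $(\eta^n,m^n)\to(\eta,m)$ uniformly on $[0,T]$, in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
The increments of $I$ after time $t$ are independent of $\mathcal H_t$, so $\mathcal F^I_t=\mathcal H_t$ for all $t\le T$. Hence $(\eta,m)=\Phi(I)$ on $[0,T]$ for a nonanticipative Borel map $\Phi$. Let $k^n$ have first component $(2\|h\|_\infty+1)(t\wedge\frac1n)$ and all other components zero, and set $(\eta^n,m^n):=\Phi(I+k^n)$. By the Cameron--Martin theorem this process solves \eqref{sys} with $I+k^n$ in place of $I$. On $[0,1/n]$ the derivative of $\eta^n-\eta$ is then at least $1$, and (i) follows.

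The Cameron--Martin norm of $k^n$ tends to zero, so the densities of the laws of $I+k^n$ with respect to Wiener measure are bounded in $L^2$. Approximating $\Phi$ in probability by continuous maps gives (ii).
\end{proof}

The second lemma says that a positive quantity cannot stay small if it tends to grow at every scale and crosses the scales in summable time. Time is measured by a clock $A$, which will be either ordinary time or a local time.

\begin{lemma}\label{lem:escape}
Let $A$ be continuous, adapted and nondecreasing, with $A_0=0$, and let $\zeta$ be a bounded stopping time with $A_\zeta>0$ a.s. Let $\gamma,\bar r>0$ and $\theta\in(0,1)$, and let $\varphi\ge0$ be nondecreasing with $\int_0^1\varphi(r)\,dr/r<\infty$. For each $n$, let $N=N^n\ge0$ be continuous and adapted, and let $\tau_i=\tau_i^n$, $i\ge0$, be nondecreasing stopping times bounded by $\zeta$, with $N_{\tau_0}>0$ on $\{\tau_0<\zeta\}$. Assume that, on $\{\tau_i<\zeta,\ 0<N_{\tau_i}<\bar r\}$,
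\begin{equation}\label{block}
A_{\tau_{i+1}}-A_{\tau_i}\le\varphi(N_{\tau_i}),\qquad
\E\Big[\big(N_{\tau_i}/N_{\tau_{i+1}}\big)^\gamma\one_{\{\tau_{i+1}<\zeta\}}\,\Big|\,\mathcal H_{\tau_i}\Big]\le\theta .
\end{equation}
If $A_{\tau^n_0}\to0$ in probability, then $\sup_{t\le\zeta}N^n_t$ does not tend to zero in probability.
\end{lemma}

\begin{proof}
Fix $n$ and $r<\bar r$. Let $\iota$ be the first index $i$ with $\tau_i=\zeta$ or $N_{\tau_i}\ge r$. By \eqref{block}, $N_{\tau_i}>0$ for $i<\iota$, and the sequence $\theta^{-i}N_{\tau_i}^{-\gamma}\one_{\{i<\iota\}}$ is a supermartingale, conditionally on $\mathcal H_{\tau_0}$. In particular $\iota<\infty$ a.s.

Consider an interval $J=(e^{-j-1},e^{-j}]$, and the first index $i_0<\iota$ with $N_{\tau_{i_0}}\in J$, if there is one. By Markov's inequality, the conditional probability that $i_0+p<\iota$ and $N_{\tau_{i_0+p}}\in J$ is at most $e^\gamma\theta^p$. The mean number of visits to $J$ before $\iota$ is therefore at most $e^\gamma/(1-\theta)$.

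On $\{\sup_{t\le\zeta}N_t<r\}$ we have $\tau_\iota=\zeta$. Summing over the intervals $J$ that meet $(0,r)$ gives
\[
\E\Big[(A_\zeta-A_{\tau_0})\one_{\{\sup_{t\le\zeta}N_t<r\}}\Big]\le\E\sum_{i<\iota}\varphi(N_{\tau_i})\le\frac{e^\gamma}{1-\theta}\int_0^{e^2r}\varphi(s)\frac{ds}s .
\]
If $\sup_{t\le\zeta} N^n_t\to0$ in probability, Fatou's lemma bounds $\E A_\zeta$ by the right-hand side. Letting $r\downarrow0$ yields $\E A_\zeta=0$, a contradiction.
\end{proof}

\subsection{A Continuous Sensor}

\begin{proposition}\label{prop:cont}
If \eqref{crit} fails, there is a bounded $\omega$-continuous function $h$ such that, in the model \eqref{two}, $\mathcal F_T^I\ne\mathcal H_T$ for every $T>0$.
\end{proposition}

The growth required by Lemma \ref{lem:escape} comes from the instability of the linear system $dx=u\,ds$, $du=x\,dB$. We need it in the following robust form, proved in Appendix \ref{app}. Write $\|(x,u)\|:=|x|\vee|u|$.

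\begin{lemma}\label{lem:linear}
There are absolute constants $R,K>1$ and $\eps_0>0$ with the following property. Let $\sigma\le K$ be a stopping time and $M$ a continuous local martingale. Let $x,u,E^1,E^2$ be continuous adapted processes, with deterministic initial values satisfying $\|(x_0,u_0)\|=1$, such that
\[
x_s=x_0+\int_0^su_t\,dt+E^1_s,\qquad u_s=u_0+\int_0^sx_t\,dM_t+E_s^2,\qquad s\le\sigma,
\]
and
\begin{equation}\label{errors}
\E\sup_{s\le\sigma}\big(|E^1_s|+|E^2_s|+|\langle M\rangle_s-s|\big)\le\eps_0 .
\end{equation}
Then, with probability at least $0.99$, either $\|(x,u)\|$ reaches $R$ by time $\sigma$, or else $\sigma<K$ and $\|(x,u)\|>1/R$ on $[0,\sigma]$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cont}]
Let $\eps\in(0,1/10)$ be an absolute constant, to be fixed in Step 3, and put $q:=1+\eps$. In this proof $C$ denotes absolute constants.
\vspace{0.1cm}

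\emph{Step 1: the sensor.} The function $\ell(r):=\omega(r)/r$ is nonincreasing, and $\int_0^1\ell^{-2/3}dr/r<\infty$ by hypothesis. In particular $\ell(0+)=\infty$. For $k\ge0$ let $p_k$ be the largest $r\le1$ with $\ell(r)\ge q^k$. Define $r_0:=1$ and $r_{k+1}:=(r_k/4)\wedge p_{k+1}$. Then $r_k\le p_k$ and $r_k/r_{k+1}\le4p_k/p_{k+1}$. Since $\ell<q^{k+1}$ on $(p_{k+1},p_k]$, it follows that
\begin{equation}\label{summable}
\sum_kq^{-2k/3}\log(r_k/r_{k+1})<\infty .
\end{equation}
Set $c_k:=\sqrt{2(q^{2k}-q^{2k-2})}\le2\sqrt\eps\,q^k$ and
\[
f(y):=\sum_{i\ge1}c_ir_i\sin(y/r_i),\qquad h:=1+\frac f{|\mathbf a|},\qquad D_k(y):=\sum_{i=1}^kc_i\cos(y/r_i).
\]
The function $h$ is bounded, $h(0)=1$, and $|D_k|\le\sum_{i\le k}c_i\le3q^k/\sqrt\eps$.

Let $r\in(r_{k+1},r_k]$. The sequence $(r_i)$ decreases at least by a factor $4$ at each step. Hence the terms with $i>k$ contribute at most $C\sqrt\eps\,q^kr$ to $|f|$. As $q^kr\le\omega(r)$, this shows that $f$ is $\omega$-continuous. Taylor's formula for the terms with $i\le k$ also gives, for $|\delta|\le2Rr$,
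\begin{equation}\label{taylor}
|f(y+\delta)-f(y)-\delta D_k(y)|\le\sum_{i\le k}\frac{c_i\delta^2}{2r_i}+C\sqrt\eps\,q^kr\le CR^2\sqrt\eps\,q^kr .
\end{equation}

Next, $D_k^2$ is a trigonometric sum with constant term $\frac12\sum_{i\le k}c_i^2=q^{2k}-1$. Its nonconstant terms that come from indices $j\le i$ have frequency at least $3/(4r_i)$, and $\sum_{j\le i}c_ic_jr_i<\infty$. So $D_k^2-(q^{2k}-1)=\frac12\Psi_k''$, where $\Psi_k$ and $\Psi_k'$ are bounded uniformly in $k$. The process $\eta$ is a Brownian motion with bounded drift. It\^o's formula for $\Psi_k(\eta)$ therefore gives, for every finite stopping time $\tau$,
\begin{equation}\label{aver}
\E\Big[\sup_{t\le1}\Big|\int_\tau^{\tau+t}\big(D_k(\eta_s)^2-q^{2k}+1\big)ds\Big|\ \Big|\ \mathcal H_\tau\Big]\le C_\eps ,
\end{equation}
with a constant independent of $k$.
\vspace{0.1cm}

\emph{Step 2: the difference of a pair.} Suppose that $\mathcal F^I_T=\mathcal H_T$, and let $(\eta',m')=(\eta^n,m^n)$ be given by Lemma \ref{lem:close}. Put $\delta:=\eta'-\eta$ and $v:=m'-m$. To remove the rough part of the drift of $\delta$, define
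\[
G(y,m):=\int_0^y\exp\Big(-2m\int_0^zh(z')\,dz'\Big)dz,\qquad\widehat\delta_t:=G(\eta'_t,m_t)-G(\eta_t,m_t).
\]
Notice that the same $m_t$ appears in both terms, and that $\frac12G_{yy}+mhG_y=0$.

Choose $\eps'\in(0,1/2)$ such that $|G_y-1|$, $|hG_y-1|$ and $m^2$ are at most $\eps$ whenever $|y|,|m|\le2\eps'$. Let
\[
\zeta:=T\wedge\inf\{t:\ |\eta_t|+|m_t|\ge\eps'\}.
\]
This time is positive and does not depend on $n$. As long as $t\le\zeta$ and $|\widehat\delta_t|\le\eps'/2$, we have $|\eta'_t|\le2\eps'$ and $|\delta_t-\widehat\delta_t|\le2\eps|\widehat\delta_t|$. The functions $G_y,G_m,G_{ym},G_{mm}$ are locally Lipschitz in $y$, and $\eta,\eta'$ have the same martingale part. At such times $t\ge1/n$, It\^o's formula yields
\begin{equation}\label{diff}
\begin{aligned}
d\widehat\delta&=h(\eta')G_y(\eta',m)\,v\,dt+O(\widehat\delta)\,dt+O(\widehat\delta)\cdot dI,\\
dv&=(1-m^2)\big(f(\eta')-f(\eta)\big)\,dB+O(v)\,dt+O(v)\cdot dI .
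\end{aligned}
\end{equation}
Here $B:=\mathbf a\cdot I/|\mathbf a|$ is a Brownian motion, and the constants in $O(\cdot)$ do not depend on $n$.

Let $\vartheta$ be the function with $\vartheta(r_k)=q^{-2k/3}$ for which $\log\vartheta$ is affine in $\log r$ on each $[r_{k+1},r_k]$, and let $\vartheta=1$ on $[1,\infty)$. It is nondecreasing, and $\int_0^1\vartheta\,dr/r<\infty$ by \eqref{summable}. Put $w(r):=r/\vartheta(r)$. The slope of $\log w$ against $\log r$ lies in $[1/2,1]$. We measure the difference by
\[
N_t:=|\widehat\delta_t|\vee w^{-1}(|v_t|).
\]
By Lemma \ref{lem:close}, $N_{1/n}>0$, and $\sup_{t\le\zeta}N_t\to0$ in probability as $n\to\infty$.
\vspace{0.1cm}

\emph{Step 3: growth at one scale.} Let $\tau_0:=\zeta\wedge1/n$. Suppose that $\tau:=\tau_i<\zeta$ and that $r:=N_\tau$ lies in $(0,\bar r)$, with $\bar r$ small. (Otherwise set $\tau_{i+1}:=\zeta$.) We work conditionally on $\mathcal H_\tau$. Let $r\in(r_{k+1},r_k]$ and $\vartheta=\vartheta(r)$, so that $q^{-2}\le\vartheta^3q^{2k}\le1$. Rescale by
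\[
x_s:=\frac{\widehat\delta_{\tau+\vartheta s}}r,\qquad u_s:=\frac{v_{\tau+\vartheta s}}{w(r)},\qquad M_s:=\vartheta\int_\tau^{\tau+\vartheta s}D_k(\eta_t)\,dB_t .
\]
Then $\|(x_0,u_0)\|=1$. Let $\sigma$ be the minimum of $K$, of $(\zeta-\tau)/\vartheta$, and of the exit time of $\|(x,u)\|$ from $(1/R,R)$. Set $\tau_{i+1}:=\tau+\vartheta\sigma$.

We check \eqref{errors}. After rescaling, the $O(\cdot)$ terms in \eqref{diff} are of order $\sqrt\vartheta$. Replacing $hG_y$ by $1$ changes $x$ by at most $\eps RK$. By \eqref{taylor} and the bound on $D_k$,
\[
\big|(1-m^2)\big(f(\eta')-f(\eta)\big)-\widehat\delta D_k(\eta)\big|\le CR^2\sqrt\eps\,q^kr\qquad\text{on }[\tau,\tau_{i+1}].
\]
The resulting error in $u$ is a martingale with bracket at most $CR^4\eps\,\vartheta^3q^{2k}K\le CR^4\eps K$. Finally, once $K\vartheta\le1$, \eqref{aver} gives
\[
\E\sup_{s\le K}\big|\langle M\rangle_s-\vartheta^3(q^{2k}-1)s\big|\le C_\eps\vartheta^2 .
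\]
Altogether, the left-hand side of \eqref{errors} is at most $CR^2K\sqrt\eps+o(1)$ as $r\downarrow0$, uniformly in $n$ and $i$. We fix first $\eps$, and then $\bar r$, so that \eqref{errors} holds.

By Lemma \ref{lem:linear}, with conditional probability at least $0.99$ either $\tau_{i+1}=\zeta$ or $\|(x_\sigma,u_\sigma)\|=R$. The bounds on the slope of $w$ show that $N_{\tau_{i+1}}\ge Rr$ in the latter case, and that $N_{\tau_{i+1}}\ge r/R^2$ in every case. Thus \eqref{block} holds with
\[
A_t=t,\qquad\varphi=K\vartheta,\qquad\gamma=1/\log R,\qquad\theta=e^{-1}+e^2/100<1 .
\]
This contradicts Lemma \ref{lem:escape}.
\end{proof}

\subsection{The Bang-Bang Sensor}

We turn to \eqref{bang}, with $\sgn0:=1$. This is \eqref{two} with $d=1$, $h=\sgn$ and no switching. The two filters of a pair are now pushed apart only while $Y$ is near zero, and the natural clock is the local time $L$ of $Y$ at zero. Local times are normalized as occupation densities. We put
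\[
\mathsf N(x,u):=|x|\vee|u|^{5/3}.
\]
The next lemma, proved in Appendix \ref{app}, describes the system that appears at small scales.

\begin{lemma}\label{lem:stable}
Let $y$ be a Brownian motion started at zero, with local time $l$ at zero and right-continuous inverse local time $(T_\lambda)$. In the same filtration, let $u$ be a continuous local martingale and $x$ a continuous process such that
\begin{equation}\label{limit}
dx_s=a\sgn(y_s)\,u_s\,ds,\qquad d\langle u\rangle_s=4|x_s|\,dl_s .
\end{equation}
Here $a\in[1/3,1]$ and $(x_0,u_0)$ are deterministic, with $\mathsf N(x_0,u_0)=1$. As $R\to\infty$, the probability of
\[
\mathcal E_R:=\Big\{\inf_{\lambda\ge0}\mathsf N(x_{T_\lambda},u_{T_\lambda})>1/R,\quad\sup_{\lambda<R^4}\mathsf N(x_{T_\lambda},u_{T_\lambda})>R\Big\}
\]
tends to one, uniformly over all such systems.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
\emph{Step 1: the blocks.} In terms of $\phi:=\operatorname{artanh}m$, the system \eqref{sys} reads
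\[
dY=\sgn(Y)\tanh\phi\,dt+dI,\qquad d\phi=\tanh\phi\,dt+\sgn(Y)\,dI .
\]
For a pair, put $\delta:=Y'-Y$, $v:=\phi'-\phi$, $N:=\mathsf N(\delta,v)$ and $\chi:=\one_{\{\sgn Y\ne\sgn Y'\}}$. Then
\begin{equation}\label{signdiff}
\dot\delta_t=\sgn(Y_t)\big(a_tv_t-2m'_t\chi_t\big),\qquad dv_t=a_tv_t\,dt-2\sgn(Y_t)\chi_t\,dI_t,
\end{equation}
where $a_t:=\int_0^1\cosh^{-2}(\phi_t+\lambda v_t)\,d\lambda\in(0,1]$.

Call a time $t$ \emph{active} if $|Y_t|\le|\delta_t|$. Active times form a closed set, which contains the zeros of $Y$ and all times with $\chi_t=1$. By \eqref{signdiff},
\begin{equation}\label{free}
\text{on an interval without active times, $|v|$ is nondecreasing and $|\dot\delta|\le|v|$.}
\end{equation}

Suppose that $\mathcal F^I_T=\mathcal H_T$. We may take $T\le1$, and we use the pairs of Lemma \ref{lem:close}. Let $\zeta:=(T/2)\wedge\inf\{t:|\phi_t|=1\}$. Then $L_\zeta>0$ a.s., and $\sup_{t\le\zeta}N_t\to0$ in probability.

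Let $\tau_0$ be the minimum of $\zeta$ and the first active time in $[1/n,T]$. We have $L_{\tau_0}\le L_{1/n}\to0$, and \eqref{free} shows that $N_{\tau_0}>0$ on $\{\tau_0<\zeta\}$. Fix a large constant $R$. Given an active time $\tau=\tau_i<\zeta$ with $r:=N_\tau\in(0,1)$, let $\tau'$ be the first active time $t\in[\tau,T]$ at which
\[
N_t\notin(r/R,Rr)\qquad\text{or}\qquad L_t-L_\tau\ge R^4r^{1/5},
\]
with $\tau'=\infty$ if there is none. Set $\tau_{i+1}:=\tau'\wedge\zeta$. In all other cases set $\tau_{i+1}:=\zeta$. Since $L$ grows only at active times, the first inequality in \eqref{block} holds with $A=L$ and $\varphi(r)=R^4r^{1/5}$.

By Lemma \ref{lem:escape}, it remains to prove the second inequality for small $r$. We condition on $\mathcal H_\tau$ and shift time so that $\tau=0$. We then have a pair on a time interval of length at least $T/2$, with $|Y_0|\le|\delta_0|\le N_0=r$ and $|\phi_0|\le1$.
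\vspace{0.1cm}

\emph{Step 2: large drops are rare.} Let $\beta\le1/(2R)$, and suppose that $\tau'<\zeta$ and $N_{\tau'}\le\beta r$. Let $\varsigma$ be the supremum of the active times in $[0,\tau')$. Then $N_\varsigma\ge r/R$, so $\varsigma<\tau'$. By \eqref{free}, $|\dot\delta|\le|v|\le(\beta r)^{3/5}$ on $(\varsigma,\tau')$. It follows that $|\delta_\varsigma|\ge r/R$, and hence that
\[
1\ge\tau'\ge t_\beta:=\frac{r^{2/5}\beta^{-3/5}}{2R},\qquad L_{t_\beta}\le R^4r^{1/5}.
\]
For a Brownian motion started in $[-r,r]$ one has $\P(L_t\le z)\le(z+r)/\sqrt t$. The drift of $Y$ is bounded by $1$. Girsanov's theorem and the Cauchy--Schwarz inequality therefore give
\[
\P(\tau'<\zeta,\ N_{\tau'}\le\beta r)\le CR^3\beta^{3/20},
\]
with an absolute constant $C$. Take $\gamma:=1/\log R$ and $R\ge e^{20}$. For $z\ge20$, the choice $\beta=R^{-z}$ bounds the probability of $\{\tau'<\zeta,\ (r/N_{\tau'})^\gamma\ge e^z\}$ by $Ce^{60-3z}$. Consequently
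\begin{equation}\label{second}
\E\big[(r/N_{\tau'})^{2\gamma}\one_{\{\tau'<\zeta\}}\big]\le C_1,
\end{equation}
where $C_1$ is an absolute constant. Using Lemma \ref{lem:stable}, we now fix $R\ge e^{20}$ such that $\P(\mathcal E_R)>1-1/(4C_1)$ for every system \eqref{limit}.
\vspace{0.1cm}

\emph{Step 3: the small-scale limit.} Take any sequence of pairs as at the end of Step 1, with $r\to0$. We omit the index of the sequence. Put $\eps:=r^{4/5}$ and, with $t=r^{2/5}s$,
\[
y_s:=r^{-1/5}Y_t,\qquad x_s:=\delta_t/r,\qquad u_s:=r^{-3/5}v_t .
\]
Define also
\[
\Gamma_s:=\frac1\eps\int_0^s\one_{\{\sgn y_p\ne\sgn(y_p+\eps x_p)\}}\,dp .
\]
Then $N_t=r\mathsf N(x_s,u_s)$, and \eqref{signdiff} becomes
\begin{equation}\label{rescaled}
dx=a\sgn(y)u\,ds+O(r^{1/5})\,d\Gamma,\qquad du=r^{2/5}au\,ds+dM,\qquad\langle M\rangle=4\Gamma,
\end{equation}
where $M$ is a continuous martingale. The rescaled horizon tends to infinity.

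Fix $S>0$. We have $|y_0|\le\eps$, and the drift of $y$ is bounded by $r^{1/5}$. So the law of $y-y_0$ on $[0,S]$ tends to Wiener measure in total variation. In particular $y$ and its field of local times $(l^z_s)$ converge jointly in law to a Brownian motion and its jointly continuous local times. Denote running suprema of absolute values by a star. By the occupation formula,
\begin{equation}\label{occ}
\Gamma_{s'}-\Gamma_s\le2x^*_{s'}\sup_z\,(l^z_{s'}-l^z_s),\qquad s\le s'.
\end{equation}
Stop at time $S$ or when $\sup_zl^z$ reaches a level $\Lambda_0$. For small $r$, \eqref{rescaled}, \eqref{occ} and Doob's inequality give, at that time,
\[
x^*\le2+2Su^*,\qquad u^*\le2+2M^*,\qquad\E(M^*)^2\le32\Lambda_0\,\E x^*<\infty .
\]
Thus $\E x^*$ and $\E u^*$ are bounded along the sequence. As $\Lambda_0$ is arbitrary, $x_S^*$ and $u_S^*$ are bounded in probability. By \eqref{occ}, $\Gamma$ is tight in $C([0,S])$. Hence so are $M$, $u$ and $x$.

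Pass to a subsequence along which all these processes converge in law, and realize the convergence almost surely, locally uniformly. The coefficient $a$ converges to a constant in $[\cosh^{-2}(1),1]\subset[1/3,1]$. Apart from endpoints, the indicator in $\Gamma$ requires $y$ to lie between $0$ and $-\eps x$. Split $[0,S]$ into intervals on which the limit of $x$ is almost constant, and apply the occupation formula on each. This shows that $\Gamma\to\int|x|\,dl^0$. In the filtration of the limit processes, $y$ is a Brownian motion and $u$ is a continuous local martingale with bracket $4\int|x|\,dl^0$; see \cite[Chapters VI and IX]{JS}. Since $y\ne0$ at almost every time, we can also pass to the limit in the equation for $x$. The limit therefore solves \eqref{limit}.
\vspace{0.1cm}

\emph{Step 4: conclusion.} Consider a limit path in $\mathcal E_R$. The values of $(x,u)$ at the zeros of $y$ are the $(x_{T_\lambda},u_{T_\lambda})$ and their left limits in $\lambda$. So $\mathsf N(x,u)>1/R$ at all zeros of $y$. By right-continuity, there is a rational $\lambda<R^4$ with $\mathsf N(x_{T_\lambda},u_{T_\lambda})>R$. Almost surely, $y$ takes both signs in every right neighbourhood of $T_\lambda$.

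Far enough along the sequence, the approximating path thus has a zero near $T_\lambda$, at which $\mathsf N>R$ and $l^0<R^4$. Its active times satisfy $|y|\le\eps|x|$, so they can accumulate only at zeros of the limit. Hence $\mathsf N>1/R$ at all its earlier active times. The block then ends with $N_{\tau'}\ge Rr$.

The sequence was arbitrary. By Fatou's lemma there is therefore $\bar r>0$ such that
\[
\P(\tau'<\infty,\ N_{\tau'}\ge Rr)\ge1-1/(4C_1)
\]
for all the pairs under consideration with $r<\bar r$. Together with \eqref{second}, this gives
\[
\E\big[(r/N_{\tau'})^\gamma\one_{\{\tau'<\zeta\}}\big]\le e^{-1}+\tfrac12<1 .
\]
So \eqref{block} holds, and Lemma \ref{lem:escape} yields a contradiction.
\end{proof}

\section{Consequences for the Separated Problem}\label{sec:control}

The information lost in the counterexamples concerns the hidden regime, and so it matters for decisions.

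\begin{proposition}\label{prop:gap}
In the models of Proposition \ref{prop:cont} and Theorem \ref{thm:sign}, the filter $m$ is not $\FI$-adapted on any interval $[0,T]$, and pathwise uniqueness fails for \eqref{sys}. The infimum of $\E\int_0^T(\nu_t-Z_t)^2dt$ over $\FI$-progressive controls $\nu$ is strictly larger than its infimum over $\HH$-progressive controls.
\end{proposition}

\begin{proof}
Suppose that $m$ is $\FI$-adapted on $[0,T]$. Then so is $\langle m,I\rangle=\int(1-m^2)H(\eta)\,dt$. As $|m|<1$, so is $Y=I+\int mH(\eta)\,dt$, which is false. Pathwise uniqueness would make $m$ adapted, by \cite{YW}. Finally, the two infima differ by
\[
\int_0^T\E\big|m_t-\E[m_t|\mathcal F^I_t]\big|^2dt,
\]
which is positive because $m$ is continuous and not $\FI$-adapted.
\end{proof}

We now consider the model of \cite{CCF} with a diffusive indicator. The uncontrolled debt ratio $X^0$ and the indicator $\eta$ satisfy
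\[
dX^0_t=\beta(Z_t)X_t^0\,dt+\sigma X^0_t\,dW_t,\qquad d\eta_t=b_1(\eta_t,Z_t)\,dt+\sigma_1dW_t+\sigma_2dB_t .
\]
Here $Z$ is a chain with $Q$ states, $\beta(i)$ is the interest rate minus the growth rate in regime $i$, and $W,B$ are independent scalar Brownian motions, independent of $Z$. We take $\sigma,\sigma_1,\sigma_2$ to be positive constants and $b_1$ to be bounded. The government observes $(X^0,\eta)$.

\begin{corollary}
If $b_1$ is $\omega$-continuous and \eqref{crit} holds, then for every $Q$ each debt policy adapted to the observations is adapted to the innovations. If \eqref{crit} fails, then for $Q=2$, a uniform prior and any two distinct growth rates, there is an $\omega$-continuous $b_1$ for which neither the filter nor the debt ratio is adapted to the innovations. Pathwise uniqueness then fails for the system formed by the filter and the indicator.
\end{corollary}

\begin{proof}
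After an affine change of $\eta$, we may assume that $\eta_0=0$ and $\sigma_1^2+\sigma_2^2=1$. Put
\[
Y^1:=\eta,\qquad Y^2_t:=\frac1{\sigma_2}\Big(\frac1\sigma\log\frac{X^0_t}{X^0_0}+\frac{\sigma t}2-\sigma_1\eta_t\Big).
\]
Then $Y$ generates the observation filtration. It solves \eqref{obs} with the Brownian motion $(\sigma_1W+\sigma_2B,\ \sigma_2W-\sigma_1B)$ and the sensor $\big(b_1,(\beta/\sigma-\sigma_1b_1)/\sigma_2\big)$. Its innovation process is an orthogonal transform of the one in \cite{CCF}. The first claim follows from Theorem \ref{thm:main}.

For the second, label the regimes $\pm1$, write $\beta(z)=\beta_0+\beta_1z$, and take $b_1(y,z)=zh(y)$. After subtracting a deterministic drift from $Y^2$, we obtain \eqref{two} with
\[
\mathbf a=(1,-\sigma_1/\sigma_2),\qquad\mathbf b=\big(0,\beta_1/(\sigma\sigma_2)\big).
\]
Propositions \ref{prop:cont} and \ref{prop:gap} apply. The process $\log X^0_t-\beta_1\int_0^tm_s\,ds$ is $\FI$-adapted and $\beta_1\ne0$. So $X^0$ cannot be $\FI$-adapted.
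\end{proof}

\begin{remark}
These results do not contradict \cite{CCF}, where the coefficients are locally Lipschitz and the controls are adapted to the observations. They show that, below the threshold \eqref{crit}, a separated problem cannot in general be posed in the filtration of its driving Brownian motion. The criterion is sharp for classes of sensors, and we do not classify individual sensors. Nor do we treat jumps or state-dependent volatility in the observations.
\end{remark}

\appendix

\section{The Limiting Systems}\label{app}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:linear}}]
\emph{Step 1.} Consider the exact system $dx=u\,ds$, $du=x\,dB$, with $\|(x_0,u_0)\|=1$. By the Dambis--Dubins--Schwarz theorem, $u_s=b(A_s)$, where $A_s=\int_0^sx_t^2dt$ and $b$ is a Brownian motion started at $u_0$. Moreover $x_s^3/3=z(A_s)$, where $z(t):=x_0^3/3+\int_0^tb(p)\,dp$. Therefore $\|(x,u)\|\le\beta$ only if $(z,b)$ lies in the box
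\[
V_\beta:=\{|z|\le\beta^3/3,\ |b|\le\beta\}.
\]
The Gaussian vector $(z(t),b(t))$ has density at most $Ct^{-2}$, and $V_{2\beta}$ has area $C\beta^4$. The mean time spent in $V_{2\beta}$ after time $\beta$ is thus at most $C\beta^3$. By scaling, a visit to $V_\beta$ is followed by a stay in $V_{2\beta}$ of mean duration at least $c\beta^2$. Hence $V_\beta$ is visited after time $\beta$ with probability at most $C\beta$. The probability of a visit before time $\beta$ also tends to zero with $\beta$, uniformly in the starting point. We may therefore fix $R>1$ such that, for every starting point of norm one,
\[
\P\big(\inf_{s\ge0}\|(x_s,u_s)\|>1/R\big)>0.995 .
\]

On this event $(x,u)$ is a.s.\ unbounded. Indeed, if it is bounded, then $A_\infty<\infty$ and $u$ converges. Since $\dot x=u$ and $x$ is bounded, the limit of $u$ is zero. Since $x$ is Lipschitz and square integrable, also $x\to0$, which is excluded.
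\vspace{0.1cm}

\emph{Step 2.} Suppose that, with this $R$, the lemma fails for $K=n$ and $\eps_0=1/n$, for every $n$. In the $n$-th counterexample, freeze $E^1,E^2$ at time $\sigma$. Continue $M$ after $\sigma$ by an independent Brownian motion, and continue $(x,u)$ by solving the equations. The errors then tend to zero uniformly in probability, and $M-M_0$ converges in law to a Brownian motion. By the stability theorem for stochastic differential equations \cite[Theorem 5.4]{KP}, along a subsequence $(x,u)$ converges in law to a solution of the exact system, started from a point of norm one.

Let $\mathcal O_K$ be the set of paths for which there is $s<K$ such that the norm exceeds $R$ at $s$ and exceeds $1/R$ on $[0,s]$. This set is open. By Step 1, it has limiting probability greater than $0.99$ for some finite $K$. So $\mathcal O_n$ has probability greater than $0.99$ in the $n$-th example, for some large $n$. On $\mathcal O_n$, the first alternative of the lemma holds if $s\le\sigma$, and the second holds if $s>\sigma$. This is a contradiction.
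\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem:stable}}]
Put $X_\lambda:=x_{T_\lambda}$, $U_\lambda:=u_{T_\lambda}$ and $S_\lambda:=\int_0^{T_\lambda}\sgn(y_s)\,ds$. By the strong Markov property, scaling and symmetry, $S$ is a symmetric $1/2$-stable L\'evy process in the time-changed filtration. The process $u$ is constant on the excursions of $y$. Hence $U$ is a continuous local martingale with bracket $4\int_0^\lambda|X_p|\,dp$, and $X=x_0+a\int U\,dS$.

An integral $\int V\,dS$ of a predictable process against a symmetric $\alpha$-stable process is a process of the same law as $S$, run with the clock $\int|V|^\alpha$ \cite{Ka}. On an extension of the space we can thus write
\[
X_\lambda=x_0+\widehat S\Big(\int_0^\lambda|aU_p|^{1/2}dp\Big),\qquad U_\lambda=u_0+\widehat B\Big(4\int_0^\lambda|X_p|\,dp\Big),
\]
where $\widehat S$ has the law of $S$ and $\widehat B$ is a Brownian motion. The same representation is available from any stopping time onwards.

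We first bound the infimum. Let $\beta\in(0,1)$, and let $\lambda_1$ be the first time at which $|X|\ge\beta$ or $|U|\le1/2$. If $|x_0|\ge\beta$, then $\lambda_1=0$. Otherwise $|u_0|=1$. Before $\lambda_1$, the clock of $\widehat S$ then runs at rate at least $1/3$, and the clock of $\widehat B$ at rate at most $4\beta$. In either case $\lambda_1\le1$ and $|X_{\lambda_1}|\ge\beta$, except with probability at most
\[
\P\big(\sup_{[0,1/3]}|\widehat S|\le2\beta\big)+\P\big(\sup_{[0,4\beta]}|\widehat B|\ge1/2\big).
\]
This tends to zero with $\beta$. Before $\lambda_1$ we have $\mathsf N(X,U)\ge2^{-5/3}$.

The process $S$ is transient, and its potential kernel is a multiple of $|z|^{-1/2}$; see \cite{BG}. This function is excessive. By the maximal inequality for supermartingales, if $|X_{\lambda_1}|\ge\beta$ then $\inf_{\lambda\ge\lambda_1}|X_\lambda|\le1/R$ has conditional probability at most $(R\beta)^{-1/2}$. With $\beta=R^{-1/2}$, the first condition in $\mathcal E_R$ holds with probability tending uniformly to one.

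Suppose now that $1/R<\mathsf N(X_\lambda,U_\lambda)\le R$ for all $\lambda<R^4$. At each such $\lambda$, either $|X_\lambda|>1/R$ or $|U_\lambda|>R^{-3/5}$. One of the two clocks therefore exceeds $R^3/6$. So either $|\widehat B|$ or $|\widehat S|$ stays below $2R$ on $[0,R^3/6]$. By scaling, the probability of this tends to zero as $R\to\infty$.
\end{proof}

\end{document}
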